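\documentclass[12pt]{amsart}
\usepackage{amssymb,a4wide,hyperref}

\newcommand{\abs}[1]{\left|{#1}\right|}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\PGL}{\operatorname{PGL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\SO}{\operatorname{SO}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Sh}{\operatorname{Sh}}
\newcommand{\Bun}{\operatorname{Bun}}
\newcommand{\val}{\operatorname{val}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Kl}{\operatorname{Kl}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\bs}{\backslash}
\newcommand{\swrz}{\mathcal{S}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Per}{\mathcal{P}}
\newcommand{\Whit}{\mathcal{W}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\oo}{\mathfrak{o}}
\newcommand{\z}{\mathfrak{z}}
\renewcommand{\O}{\mathcal{O}}
\renewcommand{\H}{\mathcal{H}}
\newcommand{\sm}[4]{\left(\begin{smallmatrix}{#1}&{#2}\\{#3}&{#4}\end{smallmatrix}\right)}

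\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\begin{document}

\title[On the cubic Shimura lift to $G_2$]{On the cubic Shimura lift to $G_2$: the Fourier--Jacobi period}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We introduce a period on the split group $G_2$ and prove that it detects the Shimura lift from the triple cover of $G_2$. The period is the integral of a cusp form against a theta function over the Jacobi subgroup of the Heisenberg parabolic. Over any number field containing the cube roots of unity, a near equivalence class in the generic cuspidal spectrum has a non-zero period if and only if it is the lift of a generic representation in the genuine discrete spectrum of the cover. There are no conditions at the ramified or archimedean places. The proof compares two relative trace formulas. Its main step is a Fundamental Lemma for the full spherical Hecke algebras, which we deduce from Verdier duality and a mean square estimate, with no evaluation of exponential sums of rank two.
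\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

In this paper we characterize the image of a higher rank cubic Shimura lift by a period. Let $E$ be a number field containing the cube roots of unity, with adele ring $\A$, and let $G$ be the split group of type $G_2$. The Heisenberg parabolic subgroup of $G$ has derived group $J=\SL_2\ltimes U$. Here $U$ is a Heisenberg group of dimension five, on whose abelianization $\SL_2$ acts by the symmetric cube. The Weil representation is a true representation of $J(\A)$, and it gives theta functions $\vartheta_\phi$ on $J(E)\bs J(\A)$. For a cusp form $\varphi$ on $G(\A)$ we set
\begin{equation}\label{eq period}
\Per(\varphi,\phi)=\int_{J(E)\bs J(\A)}\varphi(j)\overline{\vartheta_\phi(j)}\,dj.
\end{equation}
We show that on the generic spectrum this period is non-zero exactly for the near equivalence classes that come from generic representations of the triple cover of $G$. See Theorem~\ref{thm global}.

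Few results of this kind are known. The classical Shimura lift is governed by torus periods, and Jacquet \cite{J1} treated it by a relative trace formula. For the double cover of $\GL_n$ he proposed orthogonal periods \cite{J2}. For the triple cover of $\SL_2$, Ginzburg, Rallis and Soudry \cite{GRS} found the period against the restriction of $\vartheta_\phi$ to $\SL_2$, and Mao and Rallis \cite{MR} gave the corresponding trace formula. Bump, Friedberg and Ginzburg \cite{BFG} conjectured that the lift from the triple cover of $\SL_3$ to $\PGL_3$ is detected by the minimal representation of $\SO_8$. Friedberg and Offen proved the Fundamental Lemma for this conjecture, first for the unit elements \cite{FO1} and then for the spherical Hecke algebras \cite{FO2}. They point out in \cite{FO2} that no period had been proposed for any other cover of higher rank and degree greater than two. The present work supplies such a period and carries the comparison through to its global conclusion.

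We were led to \eqref{eq period} by the following heuristic, in the language of \cite{BZSV}. A Shimura lift comes with an isogeny of maximal tori. In the examples above, the kernel of the isogeny is the generic stabilizer of the Hamiltonian space attached to the period. For the triple cover of $G_2$ the isogeny has degree three and exchanges long and short roots. It modifies only one simple root, so one should induce the rank one period of \cite{GRS} along that root. This gives \eqref{eq period}. The heuristic plays no part in the proofs.

The orbital integrals on the two sides depend on two parameters $(s,y)$. Away from $s=y=0$ they reduce to integrals of rank one, and the difficulty lies at the origin. In \cite{FO1,FO2} the analogous integrals are evaluated explicitly. We argue differently. Over a function field, each family of orbital integrals defines a trace function on a space of pairs of polynomials. We show that both functions are self-dual under Verdier duality. They agree at squarefree coprime pairs, by an identity of Duke and Iwaniec \cite{DI}. Bessel's inequality shows that the remaining pairs carry a negligible part of the mean square. A self-dual function with negligible mean square is zero, and the Fundamental Lemma follows.

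Several ideas in this argument have earlier sources. Ng\^o \cite{Ngo} proved the Jacquet--Ye Fundamental Lemma by continuation from a generic locus, and Do \cite{Do} adapted his method to the double cover of $\GL_n$. Our compactifications are Zastava spaces \cite{BFGM}. We treat their boundaries by the equivariance argument of \cite{FGV}. The mean square estimate uses the Whittaker integral of a matrix coefficient, as in \cite{LM}.

For the global theorem we match only the test functions that vanish near the origin. We show that these suffice, because a distribution concentrated at the origin cannot have discrete spectrum. The period is regularized by one Hecke operator, in the manner of \cite{Ic}.

Our results have three limitations. They concern generic representations and near equivalence classes. On the cover we work with the discrete spectrum and do not decide cuspidality. In characteristic zero, the Fundamental Lemma is obtained only in sufficiently large residual characteristic, which is all that the global theorem requires.

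The sections are arranged as follows. Section~\ref{sec notation} introduces the groups and the orbital integrals, and Section~\ref{sec statements} states the main theorems. Section~\ref{sec rank one} contains the reductions to rank one. The mean square estimate is proved in Section~\ref{sec mean} and the self-duality in Section~\ref{sec dual}. We combine them in Section~\ref{sec FL} to prove the Fundamental Lemma. In Section~\ref{sec global} we compare the two trace formulas.

\section{Notation, set up and the orbital integrals}\label{sec notation}

\subsection{Notation}
We regard $G$ as a group over $\Z[1/6]$, with split torus $T$, Lie algebra $\g$ and simple roots $\alpha$ (short) and $\beta$ (long). We use the following notation:
\begin{itemize}
\item $\gamma=3\alpha+\beta$, $\eta=3\alpha+2\beta$, and $\rho$ is half the sum of the positive roots;
\item for a root $a$, $N_a=\{x_a(b)\}$ is the root subgroup, $e_a$ a root vector, and $L_a\simeq\SL_2$ the group generated by $N_{\pm a}$;
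\item $V$ is the seven dimensional representation, with weight vectors $v_a$ and cross product $\times$, so that $\g$ is a direct summand of $\wedge^2V$;
\item $P=MU$ is the standard parabolic subgroup with $L_\alpha\subset M\simeq\GL_2$, $\bar U$ is the opposite of $U$, and $J=L_\alpha U$ is the stabilizer of $e_\eta$;
\item $N'$ is the standard maximal unipotent subgroup, and $N=N_\alpha\bar U$ is the one with simple roots $\alpha$ and $-\gamma$;
\item $R$ denotes right translation.
\end{itemize}

Let $F$ be a local field of characteristic not $2$ or $3$ that contains a primitive cube root of unity. In particular $-3$ is a square in $F$. Fix a non-trivial character $\psi$ of $F$ and the self-dual measure, and put
\[
\psi_N(n)=\psi(n_\alpha+n_{-\gamma}),\qquad \psi_{N'}(n)=\psi(n_\alpha+n_\beta).
\]
By the \emph{unramified case} we mean that $F$ is non-archimedean of residual characteristic $p>3$ and that the conductor of $\psi$ is the ring of integers $\O$. Then $\varpi$ is a uniformizer, $q$ is the size of the residue field and $K=G(\O)$.

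\subsection{The relative orbital integrals}
The Weil representation $\omega$ of $J(F)$ acts on the Schwartz functions on $F^2$; see \cite{GRS,MR}. The group $N_\beta N_{\alpha+\beta}$ acts by translations, and $A=N_{2\alpha+\beta}N_\gamma N_\eta$ acts by multiplication by characters. We scale the parametrizations of the root subgroups so that
\begin{equation}\label{eq weil}
\begin{aligned}
\omega(x_\eta(c)x_\gamma(b))\phi(y,x)&=\psi(c-by)\phi(y,x),\\
\omega(x_\alpha(b))\phi(y,x)&=\psi\Big(\frac{(x+by)^3-x^3}{27y}\Big)\phi(y,x+by),\\
\omega(\alpha^\vee(t))\phi(y,x)&=\abs{t}^2\phi(t^3y,tx).
\end{aligned}
\end{equation}
(Over a general field the last formula contains the quadratic Hilbert symbol of $t$ and $-3$, which is trivial here.)

Let $\swrz$ be the space of smooth functions $\Phi$ on $G(F)$ with values in this Schwartz space that satisfy $\Phi(jg)=\omega(j)\Phi(g)$ and have compact support modulo $J(F)$. In the unramified case, $\phi_\circ$ is the characteristic function of $\O^2$, and $\Phi_\circ\in\swrz$ is supported on $J(F)K$ and equal to $\phi_\circ$ on $K$. Put $h(s)=\gamma^\vee(s)^{-1}$. The regular relative orbital integrals are
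\[
I(s,y;\Phi)=\int_{N(F)}\Phi(h(s)n)(y,0)\,\psi_N(n)^{-1}\,dn,\qquad s,y\in F^*.
\]

\subsection{The metaplectic orbital integrals}
Let $G'$ be Matsumoto's central extension of $G(F)$ by $\mu_3$. We fix either embedding of $\mu_3$ in $\C^*$. The extension splits canonically over unipotent subgroups, and over $K$ in the unramified case. It is the cubic cover on $L_\beta$ and it splits on $L_\alpha$.

An element of $G(F)$ whose order is a power of two has a unique lift of the same order. We call it the \emph{canonical lift}. Every splitting of the extension respects canonical lifts.

Let $w$ be the representative of the long Weyl element such that $wx_a(b)w^{-1}=x_{-a}(-b)$ for $a=\alpha,\beta$. Put $t(s,y)=\alpha^\vee(s)^{-1}\beta^\vee(y)^{-1}$. Then $t(s,y)w$ has order two, and we write $\sigma(s,y)$ for its canonical lift.

Let $\swrz'$ be the space of smooth genuine functions $W$ on $G'$ that satisfy $W(ng)=\psi_{N'}(n)W(g)$ and have compact support modulo $N'(F)$. In the unramified case, $W_\circ$ is supported on $\mu_3N'(F)K$ and equal to $1$ on $K$. We define
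\[
I'(s,y;W)=\int_{N'(F)}W(\sigma(s,y)n)\,\psi_{N'}(n)^{-1}\,dn,\qquad s,y\in F^*.
\]
The pair $(s,y)$ is determined by
\[
\kappa_1=\beta(t(s,y))=s^3/y^2,\qquad \kappa_2=\alpha(t(s,y))=y/s^2.
\]

\section{Statement of the main theorems}\label{sec statements}

\subsection{The Fundamental Lemma}
In the unramified case, let $\H$ be the spherical Hecke algebra of $G(F)$ and $\H'$ the anti-genuine spherical Hecke algebra of $G'$. To a cocharacter $\lambda=a\alpha^\vee-b\gamma^\vee$ that is dominant for $N$ we attach $\lambda'=b\alpha^\vee+3a\beta^\vee$, which is dominant for $N'$. Let $T_\lambda$ be $q^{-a-b}$ times the characteristic function of $K\lambda(\varpi)K$. Let $T'_\lambda\in\H'$ be supported over $K\lambda'(\varpi)K$, with value $q^{-3a-b}$ at $\sigma(\varpi^{-b},\varpi^{-3a})$.

These functions form bases of $\H$ and $\H'$, and they are self-adjoint. By Macdonald's formula, $T_\lambda$ and $T'_\lambda$ have the same Satake transform. It is the Hall--Littlewood polynomial of the dual group $G_2(\C)$ with index $\lambda$ and parameter $q^{-1}$. For covers this follows from the Gindikin--Karpelevich formula of \cite{McN} by Casselman's argument; see also \cite[Appendix~A]{PP} and \cite{BP}. Thus
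\[
\Sh(T_\lambda)=T'_\lambda
\]
defines an algebra isomorphism $\Sh:\H\to\H'$. It is the unramified Shimura correspondence.

Let $S_\lambda\in\H$ correspond to the irreducible character of highest weight $\lambda$, and put $S'_\lambda=\Sh(S_\lambda)$. Then $S_\lambda-T_\lambda$ is a combination of the $T_\mu$, $\mu<\lambda$, with coefficients in $q^{-1}\Z[q^{-1}]$. We abbreviate $R(f)\Phi$ to $f\Phi$.

\begin{theorem}\label{thm FL}
There is a constant $p_0$ with the following property. In the unramified case, suppose that $F$ has positive characteristic or that $p>p_0$. Then
\[
I(s,y;f\Phi_\circ)=I'(s,y;\Sh(f)W_\circ)\qquad\text{for all }f\in\H\text{ and }s,y\in F^*.
\]
\end{theorem}

No transfer factor appears, because we use canonical lifts.

\subsection{The global theorem}
Let $E$ be a number field containing the cube roots of unity. Let $\psi$ be a non-trivial character of $E\bs\A$, and let $G'(\A)$ be the adelic triple cover. The theta function in \eqref{eq period} is $\vartheta_\phi(j)=\sum_{v\in E^2}\omega(j)\phi(v)$.

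Write $\Whit$ and $\Whit'$ for the Fourier coefficients along $(N,\psi_N)$ and $(N',\psi_{N'})$. An automorphic representation is \emph{generic} if this coefficient is non-zero on it. The \emph{generic cuspidal spectrum} of $G$ is the orthogonal complement, in the cuspidal spectrum, of the forms whose Whittaker functions vanish identically. It contains a copy of every generic cuspidal representation.

An automorphic representation of $G(\A)$, or a genuine one of $G'(\A)$, has Satake parameters $c_v$ in $G_2(\C)$ for almost all $v$. Its \emph{class} is the family $c=(c_v)$, taken up to changes at finitely many places. We call $\pi$ a \emph{Shimura lift} of $\pi'$ if the two have the same class.

\begin{theorem}\label{thm global}
The following conditions on a class $c$ are equivalent.
\begin{enumerate}
\item The period $\Per$ is non-zero on some irreducible representation of class $c$ in the generic cuspidal spectrum of $G(\A)$.
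\item The genuine discrete spectrum of $G'(\A)$ contains a generic representation of class $c$, and for infinitely many $v$ no long root of $G_2(\C)$ takes the value $q_v$ at $c_v$.
\end{enumerate}
\end{theorem}

No root takes the value $q_v$ at the Satake parameter of an unramified generic representation of $G(E_v)$ \cite{Li}. The last condition in (2) is therefore necessary for the existence of a generic lift, and we obtain the following consequence.

\begin{corollary}
Let $\pi$ be a generic cuspidal representation of $G(\A)$. Then $\pi$ is a Shimura lift of a generic representation in the genuine discrete spectrum of $G'(\A)$ if and only if $\Per$ is non-zero on some member of the generic cuspidal spectrum that is nearly equivalent to $\pi$.
\end{corollary}

Behind the theorem is an exact identity of distributions, Proposition~\ref{prop spectral}.

\section{Reduction to rank one}\label{sec rank one}

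\subsection{Supports and leading terms}
Let $v=v_{-\alpha-\beta}$, the weight vector of $V$ fixed by $N$. Let $Q$ be the stabilizer of its line. The stabilizer of $v$ itself is $Q^\circ=L_\gamma U_Q$, where $U_Q$ is the unipotent radical of $Q$. We have $N=N_{-\gamma}U_Q$ and $J\cap Q^\circ=N_\alpha N_\gamma$.

Embed $J\bs G$ in $\g$ by $\xi(g)=\Ad(g)^{-1}e_\eta$. The open double coset $\Omega=PQ=JQ^\circ$ is defined by $\xi(g)v\ne0$. For $\xi\in\g$ and $v'\in V$, let $X(\xi,v')$ be the projection of $(\xi v')\wedge((\xi v')\times v')$ to $\g$. This is a covariant of degree three in $v'$. After scaling by a unit of $\Z[1/6]$ we have $X(e_\eta,v)=e_\gamma$. Hence
\[
\Ad(gg_1)^{-1}e_\gamma=X(\xi(gg_1),g_1^{-1}v),\qquad g\in Q^\circ,\ g_1\in G.
\]
Suppose that $F$ is non-archimedean. Comparing the left action of $N_\gamma$ with the right invariance of $\Phi\in\swrz$ gives
\begin{equation}\label{eq ybound}
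\Phi(gg_1)(y,x)\ne0\quad\Longrightarrow\quad\abs{y}\le C_\Phi\,\|X(\xi(gg_1),g_1^{-1}v)\|,\qquad g\in Q^\circ(F),
\end{equation}
with $C_{\Phi_\circ}=1$.

\begin{lemma}\label{lem leading}
In the unramified case, $I(s,y;S_\lambda\Phi_\circ)$ and $I'(s,y;S'_\lambda W_\circ)$ vanish unless $\abs s\le q^b$ and $\abs y\le q^{3a}$. If $\abs s=q^b$ and $\abs y=q^{3a}$, then both equal $q^{-3a-b}$.
\end{lemma}

\begin{proof}
On the support of $S_\lambda$, the norms in $\g$ and $V$ are at most $q^b$ and $q^a$. The $e_\eta$-coordinate of $\xi(h(s)n)$ is $s$. This bounds $s$, and \eqref{eq ybound} bounds $y$.

By the Casselman--Shalika formula \cite{CS},
\[
I(s,y;S_\lambda\Phi_\circ)=q^{a+b}I(s,y;R(\lambda(\varpi))\Phi_\circ).
\]
Moving $\lambda(\varpi)$ to the left of $n$ gives the factor $q^{-2(a+b)}$. In the extreme case $h(s)\lambda(\varpi)\in\alpha^\vee(\varpi^a)h(\O^*)$, so \eqref{eq weil} gives the factor $q^{-2a}$. The remaining integrand is the characteristic function of $N(\O)$.

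On the cover we integrate over elements $n_1\sigma(s,y)n_2$ in the support of $S'_\lambda$. Their corner entries in $V$ and $\g$ are $s$ and $y$ up to units, and their norms are at most $q^b$ and $q^{3a}$. In the extreme case $n_1$ and $n_2$ are therefore integral, and only $T'_\lambda$ contributes. A lift of $\lambda'(\varpi)$ commutes with $T(\O)$. Hence $\sigma(s,y)\in T(\O)\sigma(\varpi^{-b},\varpi^{-3a})$, which gives the value.
\end{proof}

\begin{lemma}\label{lem units}
In the unramified case, consider $I$ and $I'$ for right $K$-invariant test functions. Let $m_1,m_2,u\in\O^*$. Replacing the characters in the two integrals by
\begin{equation}\label{eq psim}
\psi(m_1n_\alpha+m_2n_{-\gamma})\quad\text{and}\quad\psi(m_1^3n_\beta+m_2n_\alpha)
\end{equation}
amounts on both sides to replacing $(\kappa_1,\kappa_2)$ by $(m_1^3\kappa_1,m_2\kappa_2)$. For the integrals of Theorem~\ref{thm FL}, replacing $\psi$ everywhere by $\psi(u\,\cdot)$ amounts on both sides to replacing $\kappa_i$ by $u^2\kappa_i$.
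\end{lemma}

\begin{proof}
For the first statement, translate on the right by $T(\O)$ and use \eqref{eq weil}. On the cover, the element used lies in the image of $(t_1,t_2)\mapsto\alpha^\vee(t_1)\beta^\vee(t_2^3)$. It is central in the preimage of $T(F)$, so canonical lifts are preserved.

For the second statement, conjugate by $\rho^\vee(u)$ on the cover. On the relative side, left translation by $h(u)^{-1}$ changes the central character of $\omega$ as required and multiplies $(\kappa_1,\kappa_2)$ by $(u^{-1},u)$. Now apply the first statement with $m_1=m_2=u$.
\end{proof}

\subsection{Two formulas for each orbital integral}
Put $(c,e)=(y,s)$ if $i=1$ and $(c,e)=(s,y)$ if $i=2$. The $i$-th formula describes the integral as $c\to0$. On the relative side, set
\begin{align*}
\Psi_1(s;y,x)&=\int_{\bar U(F)}\Phi(h(s)u)(y,x)\psi_N(u)^{-1}du,\\
\Psi_2(y;g)&=\int_{U_Q(F)}\Phi(gu)(y,0)\psi_N(u)^{-1}du,\qquad g\in L_\gamma(F).
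\end{align*}
Writing $n=x_\alpha(b)u$, respectively $n=x_{-\gamma}(b)u$, we find
\begin{align}
I(s,y;\Phi)&=\int_F\Psi_1(s;y,by/s)\,\psi\Big(\frac{b^3}{27\kappa_1}-b\Big)\,db\label{eq r1}\\
&=\int_F\Psi_2\Big(y;\sm{0}{-1/(sb)}{sb}{s}\Big)\,\psi(-b-\kappa_2/b)\,db.\label{eq r2}
\end{align}

On the cover, let $a=\beta$ if $i=1$ and $a=\alpha$ if $i=2$. Let $P_i$ be the standard maximal parabolic subgroup containing $L_a$, with unipotent radical $U_i$. Write $t(s,y)w=\sm{0}{-1/c}{c}{0}w_e$, with the matrix in $L_a$. Then $w_e$ depends only on $e$, and it conjugates $x_a(b)$ to $x_a(b/(c^2\kappa_i))$. Choose a lift of $w_e$ and put $\Psi'_i(e;g)=\int_{U_i(F)}W(gw_eu)\psi_{N'}(u)^{-1}du$. Then
\begin{equation}\label{eq r3}
I'(s,y;W)=\int_F\zeta\,\Psi'_i\Big(e;\sm{1/d}{0}{c}{d}\Big)\,\psi(-b-\kappa_i/b)\,db,\qquad d=\frac{b}{c\kappa_i}.
\end{equation}
Here we use Steinberg's lift of the diagonal part, and $\zeta\in\mu_3$. Up to a factor independent of $b$, $\zeta$ is the cubic Hilbert symbol $(c,d)^{\pm1}$ if $i=1$, and is $1$ if $i=2$.

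\begin{lemma}\label{lem simple}
In the unramified case, let $s,y\in\O$ with $\val(sy)\le1$. Then $I(s,y;\Phi_\circ)=I'(s,y;W_\circ)$. The common value is $1$ if $s$ and $y$ are units. If $\val(c)=1$, it is
\[
\Kl_i(\kappa_i)=\sum_{\substack{u,u'\in(\O/\varpi\O)^*\\uu'=\varpi^2\kappa_i}}\chi_i(u/u')\,\psi\Big(\frac{u+u'}{\varpi}\Big),
\]
where $\chi_1$ has order three and $\chi_2$ is trivial.
\end{lemma}

\begin{proof}
The case of units is contained in Lemma~\ref{lem leading}. Let $e$ be a unit and $\val(c)=1$. For each of $\Psi_1$, $\Psi_2$ and $\Psi'_i$, the support of the integrand lies in the relevant open cell over $\O$. For $\Psi_2$ this follows from \eqref{eq ybound}, and in the other cases the corner entry is a unit. Hence $\Psi_1(s;\cdot)=\phi_\circ$, and the other functions are the basic Whittaker functions of rank one. (For $\Psi'_i$ this holds up to a cube root of unity.)

Thus \eqref{eq r2} equals $\Kl_2(\kappa_2)$, and \eqref{eq r1} equals
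\[
\sum_{b\in\varpi^{-1}\O/\O}\psi(b^3/\kappa_1-3b).
\]
This sum is $\Kl_1(\kappa_1)$ by the identity of Duke and Iwaniec \cite{DI}. Finally \eqref{eq r3} is a cube root of unity times the real number $\Kl_i(\kappa_i)$. Since $\sigma(s,y)$ is an involution, the substitution $g\mapsto g^{-1}$ shows that $I'(s,y;W_\circ)$ is real. It therefore equals $\Kl_i(\kappa_i)$.
\end{proof}

\subsection{Matching away from the origin}
In this subsection $F$ has characteristic zero. Let $\swrz_1$ consist of those $\Phi$, supported in $P\bar U$, for which $\Phi(h(s)u)(y,x)$ has compact support in $F^*\times\bar U(F)\times F^2$. Let $\swrz_2$ consist of those $\Phi$, supported in $\Omega$, for which $\Phi(g)(y,0)$ has compact support in $(N_\gamma\bs Q^\circ)(F)\times F^*$. Let $\swrz'_i$ consist of the $W$ supported over $P_iwP_i$. On these spaces, $\Psi_i$ and $\Psi'_i$ run through all compactly supported smooth functions with the appropriate equivariance.

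For $\tau\in F^*$ and $e=\tau^2$, put $r=\tau^3/y$ if $i=1$ and $r=\tau/s$ if $i=2$. Then $r^2=\kappa_i$. The element $a^\vee(-cr)w_e$ depends only on $\tau$. It centralizes $L_a$, and its square is $a^\vee(-1)$. Let $\sigma_i(\tau)$ be its canonical lift. The singular orbital integrals are
\begin{gather*}
I_1(\tau;\Phi)=\Psi_1(\tau^2;0,-3\tau),\qquad I_2(\tau;\Phi)=\Psi_2\Big(\tau^2;\sm{0}{1/\tau}{-\tau}{0}\Big),\\
I'_i(\tau;W)=\int_{U_i(F)}W(\sigma_i(\tau)u)\psi_{N'}(u)^{-1}du.
\end{gather*}
We say that $\Phi$ and $W$ \emph{match} if $I(s,y;\Phi)=I'(s,y;W)$ for all $s,y\in F^*$.

\begin{proposition}\label{prop transfer}
\begin{enumerate}
\item Every $\Phi\in\swrz_i$ matches some $W\in\swrz'_i$, and conversely.
\item Suppose that $\Phi$ and $W$ match. If $F=\C$, suppose also that they lie in $\swrz_1+\swrz_2$ and $\swrz'_1+\swrz'_2$. Then $I'_1(\tau;W)=\abs3^{1/2}I_1(\tau;\Phi)$ and $I'_2(\tau;W)=I_2(\tau;\Phi)$.
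\end{enumerate}
\end{proposition}

\begin{proof}
Apply stationary phase to \eqref{eq r1}--\eqref{eq r3}, in the variable $cb$, as $c\to0$. The phase $-b-\kappa_i/b$ has critical points $b=-r$, with value $2r$ and quadratic coefficient $1/r$. The phase in \eqref{eq r1} has critical points $b=-3r$, with value $2r$ and quadratic coefficient $-1/(3r)$. Since $-3$ is a square, the two Weil indices agree. Call their value $\mathfrak w(r)$.

The symbol $\zeta$ is locally constant in $d$, uniformly in $c$, so it matters only at the critical points. There we use
\[
\sigma(s,y)=x_a(r)x_{-a}(-1/r)x_a(r)\,\sigma_i(\tau).
\]
This holds because the right side is a product of two commuting elements of order four. With these lifts the symbol is a power of $(r,-b/r)$, and it is trivial near $b=-r$.

For test functions in $\swrz_i$ or $\swrz'_i$, the orbital integral is therefore
\begin{equation}\label{eq germ}
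\sum_{\tau^2=e}\abs{r/2}^{1/2}\mathfrak w(r)\psi(2r)f_1(c,\tau)+f_2(c,e).
\end{equation}
Here $f_1,f_2\in C_c^\infty(F\times F^*)$, and $f_2$ vanishes to infinite order along $c=0$. In the three cases, $f_1(0,\tau)$ equals $\abs3^{1/2}I_1(\tau)$, $I_2(\tau)$ and $I'_i(\tau)$.

Conversely, every function \eqref{eq germ} occurs on both sides. Indeed, the amplitude is arbitrary along the critical locus, so we may prescribe the germ of $f_1$ along $c=0$. Over $\C$ we prescribe its Taylor series recursively and use Borel's lemma. The remainder vanishes to infinite order, and we obtain it from an amplitude that cancels the oscillation. This proves (1).

The function \eqref{eq germ} determines $f_1(0,\tau)$, which proves (2) for these test functions. Now let $F$ be non-archimedean and the test functions arbitrary. Cutting off $e$ to a compact open subset of $F^*$ produces elements of $\swrz_i$ and $\swrz'_i$. For $\swrz_2$, note that \eqref{eq ybound} confines $\xi(g)$ to a compact subset of $J\bs\Omega$, and that $N_\alpha$ translates $x$. So (2) holds in general.
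\end{proof}

\section{A mean square estimate}\label{sec mean}

In this section we are in the unramified case. Implied constants may depend on cocharacters and on valuations, but not on $F$ or $\psi$. Put
\[
\mathfrak m(i,j;\Phi)=\int_{\val(s)=i,\ \val(y)=j}\abs{I(s,y;\Phi)}^2\abs{sy}\,ds\,dy,
\]
and define $\mathfrak m(i,j;W)$ in the same way with $I'$.

\begin{proposition}\label{prop mean}
\begin{enumerate}
\item If $(i,j)\ne(-b,-3a)$, then $\mathfrak m(i,j;S_\lambda\Phi_\circ)$ and $\mathfrak m(i,j;S'_\lambda W_\circ)$ are $O(q^{-1})$.
\item If $i+j\ge2$, then $\mathfrak m(i,j;\Phi_\circ)$ and $\mathfrak m(i,j;W_\circ)$ are $O(q^{-2})$.
\end{enumerate}
\end{proposition}

We need two lemmas. For a cocharacter $\mu$, let $\abs\mu$ be the pairing of $\rho$ with the dominant conjugate of $\mu$.

\begin{lemma}\label{lem whit}
Let $\mu\ne0$. Let $f$ be a function on $N(F)\cap K\mu(\varpi)K$ that is bounded by $1$ and invariant under conjugation by $T(\O)$. Then $\int f\,\psi_N^{\pm1}=O(q^{\abs\mu-1})$. The same holds for $N'$.
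\end{lemma}

\begin{proof}
By Macdonald's formula the domain has volume $O(q^{\abs\mu})$. Let $Y$ be the subset where both simple root coordinates are integral. The average of $\psi_N$ over $T(\O)$ is $1$ on $Y$ and $O(q^{-1})$ elsewhere. So it suffices to show that $\vol(Y)=O(q^{\abs\mu-1})$, and for this it suffices to treat $f=1$. By the Casselman--Shalika formula, $\int_{N(F)}S_\nu\psi_N=0$ for $\nu\ne0$. Hence $\int_{N(F)}T_\mu\psi_N=O(q^{-1})$, as required.
\end{proof}

Give $\swrz$ and $\swrz'$ the invariant inner products for which $\Phi_\circ$ and $W_\circ$ have norm one.

\begin{lemma}\label{lem coeff}
If $\lambda\ne0$, then $\langle T_\lambda\Phi_\circ,\Phi_\circ\rangle$ and $\langle T'_\lambda W_\circ,W_\circ\rangle$ are $O(q^{-1})$.
\end{lemma}

\begin{proof}
The second is $\int_{N'(F)}T'_\lambda\psi_{N'}$, and Lemma~\ref{lem whit} applies. The first is
\[
\int_{J(F)}T_\lambda(j)\langle\omega(j)\phi_\circ,\phi_\circ\rangle\,dj.
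\]
Use the Cartan decomposition of $L_\alpha$. The double coset of $t_k=\alpha^\vee(\varpi^k)$, $k\ge0$, has volume $O(q^{2k})$. On $U(F)t_k$ the matrix coefficient is supported on $U(\O)N_\eta(F)t_kU(\O)$, a set of volume $q^{4k}$ modulo $N_\eta(F)$. Its value at $x_\eta(c)t_k$ is $q^{-2k}\psi(c)$. Since $t_k$ commutes with $L_\eta$, the contribution of $k$ is
\[
O(q^{4k})\int_FT_\lambda(x_\eta(c)t_k)\psi(c)\,dc=O(q^{4k})\big(T_\lambda(t_k)-T_\lambda(\eta^\vee(\varpi)t_k)\big).
\]
Now $\abs{k\alpha^\vee}=5k$ and $\abs{k\alpha^\vee+\eta^\vee}\ge5k+1$. The lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop mean}]
The argument is the same on the two sides, and we write it for $\swrz$. Integration over the open cell gives
\[
\|\Phi\|^2=C\int\abs{\Phi(h(s)n)(y,0)}^2\abs{sy}\,ds\,dy\,dn,\qquad C=1+O(q^{-2}).
\]
The formula for $\swrz'$ has $W(\sigma(s,y)n)$ in the integrand. The constant $C^{-1}$ is $1-q^{-6}$ for $\swrz$ and $(1-q^{-2})(1-q^{-6})$ for $\swrz'$.

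Let $\Phi=S_\lambda\Phi_\circ$, and fix a finite set $\Sigma$ of pairs $(i,j)$. For these valuations, the integrand of $I$ is supported in a conjugate $N_0$ of $N(\O)$ by $\nu(\varpi)$, where $\nu$ is independent of $F$. Compute the norm of $\int_{N_0}\psi_N(n)^{-1}R(n)\Phi\,dn$, and keep only the part with $n\in N_0$ and valuations in $\Sigma$. We obtain
\[
C\sum_\Sigma\mathfrak m(i,j;\Phi)\le\int_{N_0}\langle R(n)\Phi,\Phi\rangle\psi_N(n)^{-1}dn.
\]
The matrix coefficient is bi-$K$-invariant, and $N_0$ meets a fixed finite set of double cosets. By Lemma~\ref{lem whit} the right side is
\[
\|\Phi\|^2+\sum_{\mu\ne0}O(q^{-1})\langle T_\mu\Phi,\Phi\rangle.
\]
Lemma~\ref{lem coeff} and the orthonormality of irreducible characters show that this is $1+O(q^{-1})$. If $\lambda=0$, it is $1+O(q^{-2})$.

By Lemma~\ref{lem leading}, the pair $(-b,-3a)$ contributes $(1-q^{-1})^2$. This proves (1). Let $\lambda=0$. By Parseval's identity, the mean of $\abs{\Kl_i}^2$ is $q+O(1)$. So Lemma~\ref{lem simple} shows that the pairs $(0,0)$, $(1,0)$ and $(0,1)$ together contribute
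\[
(1-q^{-1})^2\big(1+2q^{-1}+O(q^{-2})\big)=1+O(q^{-2}).
\]
This proves (2).
\end{proof}

\section{Self-duality of the orbital integrals}\label{sec dual}

In this section $k$ is a finite field of characteristic $p>3$ with $q\equiv1\bmod3$ elements, and $k_n$ is its extension of degree $n$. All constructions are made over every $k_n$ at once.

\subsection{Trace functions}
Let $Y$ be a scheme of finite type over $k$, and identify $\overline{\mathbb Q}_\ell$ with $\C$. A \emph{trace function} on $Y$ is the function on $\bigsqcup_nY(k_n)$ attached to a virtual mixed complex. The trace functions of the simple mixed perverse sheaves form a basis for these functions, and such sheaves are pure \cite{BBD,La}. Let $f\mapsto f^*$ be the additive map that multiplies a basis element of weight $w$ by $q^{-nw}$. Then $f^*$ is the complex conjugate of the trace function of the Verdier dual \cite[Chapter~1]{Ka}.

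It follows that $*$ commutes with proper push-forward, with external products, and with multiplication by Artin--Schreier and Kummer functions. Up to a power of $q^n$, it commutes with smooth pull-back and with the Fourier transform on a vector bundle \cite{La}. In particular $*$ makes sense on quotient stacks, and it preserves equivariance with respect to a character of an algebraic group. We call $f$ \emph{self-dual of weight $w$} if $f^*=q^{-nw}f$.

\begin{lemma}\label{lem zero}
If $f$ is self-dual of weight $w$ and $\sum_{Y(k_n)}\abs f^2=o(q^{nw})$, then $f=0$.
\end{lemma}

\begin{proof}
The weights of the constituents of $f$ are symmetric about $w$. If $f\ne0$, the largest weight $w'$ is therefore at least $w$. By the orthogonality relations for perverse sheaves \cite[Chapter~1]{Ka}, the sequence $q^{-nw'}\sum\abs f^2$ has a positive Ces\`aro limit. This is a contradiction.
\end{proof}

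For $F=k((z))$, the cover $G'$ is obtained from the determinant line bundle of $V$ and a cubic character of $k^*$. This uses only that the Dynkin index of $V$, which is $2$, is prime to $3$. We regard genuine functions as functions on the corresponding $\mathbb G_m$-torsors. Canonical lifts vary algebraically. Indeed, if a lift $\tilde g$ of an involution has square $c\in\mathbb G_m$, then $c\tilde g$ represents the canonical lift.

The functions $S_\lambda$ and $S'_\lambda$ are self-dual on the affine Grassmannian. This is part of the geometric Satake theory, for which see \cite{FL} in the twisted case. It may be seen directly as follows. By Macdonald's formula, $S'_\lambda$ is a trace function. By Braden's theorem \cite{Br}, $*$ exchanges the sums over opposite semi-infinite orbits. Hence $(S'_\lambda)^*$, suitably normalized, has the same Satake transform as $S'_\lambda$. The same argument applies to $S_\lambda$.

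\subsection{The global families}
Let $\oo=k[z]$ and $F_\infty=k((1/z))$, and let $\A_f$ be the ring of finite adeles of $k(z)$. We use the additive character given by the residues of $dz$. Fix $\lambda$. At the place $z=0$ take the test functions $S_\lambda\Phi_\circ$ and $S'_\lambda W_\circ$. At the other finite places take $\Phi_\circ$ and $W_\circ$.

Let $B$ be the smooth variety of quadruples of polynomials $(Q_1,Q_2,m_1,m_2)$ such that $Q_i$ has degree exactly $d_i$, while $m_i$ has degree less than $d_3$ and is prime to $D=zQ_1Q_2$. Put
\[
s=z^{-b}Q_1,\qquad y=z^{-3a}Q_2,\qquad \mathbf I=\prod_{v\mid D}I_v(s,y),\qquad\mathbf I'=\prod_{v\mid D}I'_v(s,y).
\]
The local integrals are formed with the characters \eqref{eq psim}, both of which we denote by $\psi_m$.

\begin{proposition}\label{prop dual}
Fix $d_1$. Let $d_2$ be sufficiently large, and then let $d_3$ be sufficiently large. Then $\mathbf I$ and $\mathbf I'$ are self-dual trace functions on $B$.
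\end{proposition}

The proof occupies the rest of this section.

\subsection{Compactification and transversality}
We treat two cases together.
\begin{itemize}
\item In the \emph{relative case}, $(R_1,R_2)=(\bar U,J)$, $t=h(s)$ and $\mu=\lambda$. The Levi subgroup is $M$.
\item In the \emph{metaplectic case}, $(R_1,R_2)=(wN'w,N')$, $t=t(s,y)$ and $\mu=\lambda'$. The Levi subgroup is $T$.
\end{itemize}
Let $B_0$ be the variety of these elements $t$. Each group $R_i$ is the stabilizer of a vector $\xi_i$ in a representation. In the relative case we take $(v_{-\alpha-\beta},v_{-2\alpha-\beta})$ and $e_\eta$. In the metaplectic case we take the pairs of lowest, respectively highest, weight vectors in $V\oplus\g$.

Let $\bar S_i$ be the set of $g\in G(\A_f)/G(\hat\oo)$ such that $g^{-1}\xi_i$ is integral. Its \emph{interior} is the orbit of $1$ under $R_i(\A_f)$, and the remainder is its \emph{boundary}. Consider the Zastava space
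\[
\mathcal Z=\{(t,g_1,g_2):\ t\in B_0,\ g_1\in\bar S_1,\ tg_2\in\bar S_2\},
\]
where $g_2$ is a modification of $g_1$ at $z=0$ of type at most $\mu$.

Away from $z=0$ and the zeros of the coordinates of $t$, the two vectors are in general position, so $g_1$ and $g_2$ are trivial there. The vectors $\xi_1$ and $\xi_2$ generate $V$ under the action of $\g$ and the cross product, so the poles of $g_1$ and $g_2$ are bounded. Thus $\mathcal Z$ is a closed subscheme of finite type of a Beilinson--Drinfeld Grassmannian, and it is proper over $B_0$.

Next put
\[
\M_i=R_i(k(z))\bs\big(\bar S_i\times R_i(F_\infty)\big).
\]
Let $a_i$ be an $F_\infty$-point of the Levi subgroup, and set $C_i=R_i(F_\infty)\cap a_iG(\O_\infty)a_i^{-1}$. Then $\M_i/C_i$ is a Drinfeld compactification. It is the algebraic stack of $G$-bundles on $\mathbb P^1$ with a section of the vector bundle attached to $\xi_i$. The section is regular on $\mathbb A^1$, and at $\infty$ it lies in the $G(\O_\infty)$-orbit of $a_i^{-1}\xi_i$. So $\M_i$ is an inverse limit of algebraic stacks with smooth transition maps. Statements about $\M_i$ refer to a sufficiently deep finite level. Let $\M_1^\mu$ be obtained from $\M_1$ by adding the modification $g_2$.

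Fix a point $\zeta_0=(t_0,g_1,g_2)$ of $\mathcal Z$. After extending $k$ we may assume that it is rational. In the metaplectic case put $j_0=1$ and $\nu=\rho^\vee(z)^l$, where $l$ is a positive integer.

In the relative case put $\nu=\eta^\vee(z)^l$. Write $t_0g_2=ug_M$ with $u\in U(\A_f)$ and $g_M\in M(\A_f)$. Choose an upper triangular $j_0\in L_\alpha(F_\infty)$ such that the rank two bundle glued from $g_M$ and $j_0$ is a sum of two line bundles whose degrees differ by at most one. If $t_0g_2$ is interior, this bundle is trivial.

In both cases set
\[
j_t=(tt_0^{-1})j_0(tt_0^{-1})^{-1},\qquad a_1=t_0^{-1}j_0\nu^{-1},\qquad a_2=\nu.
\]
Note that $tt_0^{-1}\in T(\O_\infty)$.

\begin{lemma}\label{lem smooth}
For all large $l$, the map
\[
\mathcal Z\times C_1\times C_2\to\M_1^\mu\times\M_2,\qquad(t,g_1,g_2,c_1,c_2)\mapsto\big((g_1,g_2,c_1),(tg_2,j_tc_2)\big)
\]
is smooth along $\{\zeta_0\}\times C_1\times C_2$.
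\end{lemma}

\begin{proof}
Let $\mathcal Y$ be the Hecke stack of pairs of $G$-bundles with an isomorphism over $\mathbb A^1$ of relative position $\nu^{-2}$ at $\infty$. Form the fiber product
\[
(\M_1^\mu/C_1\times\M_2/C_2)\times_{\Bun_G\times\Bun_G}\mathcal Y,
\]
using the bundle attached to $g_2$ on the first factor. Consider the open substack on which the pairings of the two sections have the largest possible degree at $\infty$. There the relative position lies in $R_2(\O_\infty)\nu^{-2}T(\O_\infty)R_1(\O_\infty)$. Since $R_1\cap R_2=1$, the two sections trivialize the bundle generically, and they determine both lattices at $\infty$. This identifies the open substack with $\mathcal Z$. It is therefore enough to show that $\mathcal Y\to\Bun_G\times\Bun_G$ is smooth at the image of $\zeta_0$.

These stacks are smooth. By Serre duality, the cokernel of the differential is dual to the space of $\g$-valued one-forms that are regular for both bundles. At the finite places such a form lies in $\Ad(t_0g_2)\g(\hat\oo)\,dz$. At $\infty$ it is regular for the lattice
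\[
\Ad(j_0\nu^{-1})\g(\O_\infty)\cap\Ad(j_0\nu)\g(\O_\infty).
\]
These spaces of forms are finite dimensional and decrease with $l$. For large $l$ they consist of forms with values in the Levi subalgebra. Such a form is a regular Higgs field for the induced Levi bundle on $\mathbb P^1$. There is no non-zero such field for a torus bundle, nor for the rank two bundle chosen above.
\end{proof}

The relative dimension of this map is that of $\mathcal Y$ over $\Bun_G\times\Bun_G$. The volumes of $C_1$ and $C_2$ do not depend on $t_0$ or $j_0$, and one $l$ serves for any two points. Hence the powers of $q^n$ that arise below do not depend on $\zeta_0$. We write $\sim$ for equality up to such a power.

\subsection{The metaplectic case}
On $\M_2$ consider the function $W_\circ(g)\psi_{N'}(c)$. It is supported on the interior, which is smooth. There it is a product of Artin--Schreier and Kummer functions, so it is self-dual on the interior. Its image under $*$ is again equivariant under $R_2(F_\infty)$. By strong approximation, this image is equivariant under $R_2(\A_f)$ as a function of $g$. The character is non-trivial on the stabilizer of every boundary point, so the image vanishes on the boundary. Thus the function is self-dual.

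The same holds for the corresponding function on $\M_1$, with the character $\psi_m$ and $m$ as a parameter. Here we need only the boundary points that are interior away from $D$, and $m$ is prime to $D$. The twisted product of this function with $S'_\lambda$ is then self-dual on $\M_1^\mu$.

By Lemma~\ref{lem smooth}, the pull-back of the external product to $\mathcal Z\times_{B_0}B$ is self-dual. To form it we use the lift $\sigma(s,y)\sigma(1,1)$ of $t$. Its proper push-forward to $B$ is $\mathbf I'$. So $\mathbf I'$ is self-dual.

\subsection{The relative case}
Put $D_1=zQ_1$, and choose $d_4$ so large that $\Phi_\circ(tg_2)$ is a function on
\[
\mathcal V=(D_1^{-d_4}\oo/D_1^{d_4}\oo)^2
\]
for all points of $\mathcal Z$. This is a vector bundle over $B_0$. Let $w_m$ be the function on $\bar S_1$ that equals $\psi_m^{-1}$ on the interior and zero on the boundary. On $\mathcal Z\times_{B_0}\mathcal V$, with $m_2$ as a parameter, define
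\[
\mathcal F=w_m(g_1)\,S_\lambda(g_1^{-1}g_2)\,\Phi_\circ(tg_2)(v).
\]
This is a trace function. Indeed, we may stratify so that the Iwasawa decomposition is algebraic, and then use \eqref{eq weil}.

\begin{lemma}\label{lem star}
We have $\mathcal F^*\sim(w_m+\mathcal E)(g_1)\,S_\lambda(g_1^{-1}g_2)\,\Phi_\circ(tg_2)(v)$, where $\mathcal E$ is supported on the boundary of $\bar S_1$ and transforms under $\bar U(\A_f)$ by $\psi_m^{-1}$.
\end{lemma}

\begin{proof}
As in the metaplectic case, $*$ carries $w_m(g)\psi_m(c)^{-1}$ on $\M_1$ to a multiple of $(w_m+\mathcal E)(g)\psi_m(c)^{-1}$, with $\mathcal E$ as stated. This time $\mathcal E$ need not vanish.

Let $\phi_\infty$ be the characteristic function of $(z^{-1}\O_\infty)^2$. It is fixed by $L_\alpha(\O_\infty)$. On $\M_2$ consider the trace function
\[
\vartheta(g,j)=\sum_{v\in k(z)^2}\Phi_\circ(g)(v)\,\omega(j)\phi_\infty(v).
\]
Both $\vartheta$ and $\vartheta^*$ transform by $\psi$ under $N_\eta(F_\infty)$. At a boundary point $\Ad(g)^{-1}e_\eta$ is not primitive, so $\psi$ is non-trivial on the stabilizer in $N_\eta$. Hence both functions vanish on the boundary.

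Consider the open part of the interior where the $\SL_2$-bundle is trivial. Since $F_\infty=\oo\oplus z^{-1}\O_\infty$, it is a single orbit of the group generated by $N_\eta(F_\infty)$ and the stabilizer of $\phi_\infty$. On it $\vartheta$ is an Artin--Schreier function. Therefore $\vartheta^*\sim\vartheta$ on the image of $\{\zeta_0\}\times C_2$, whether $t_0g_2$ is interior or not.

The pull-back of $\vartheta$ to $\mathcal Z\times C_2$ is $\mathfrak F(\Phi_\circ(tg_2))$, where for a function $f$ on $\mathcal V$ we put
\[
\mathfrak Ff(c_2)=\sum_vf(v)\,\omega(j_tc_2)\phi_\infty(v).
\]
We claim that for large $l$ the transform $\mathfrak F$ is injective on each fiber and commutes with $*$ up to $\sim$.

By \eqref{eq weil}, $j_t$ acts through a linear substitution $\ell_t$ and a quadratic phase $q_t$. The unipotent part of $c_2$ has coordinates $u_1,u_2\in(z^l\O_\infty)^2$ and $u_3\in z^{2l}\O_\infty$. Up to a constant,
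\[
\mathfrak Ff=\sum_vf(v)\,\phi_\infty(\ell_tv+u_1)\,\psi_\infty\big(q_t(v)+u_2\cdot\ell_tv+u_3\big).
\]
Here $v$ runs over the vector bundle of those $v\in D_1^{-d_4}\oo^2$ with $\ell_tv\in(z^l\O_\infty)^2$. For large $l$ this bundle surjects onto $\mathcal V$, and the space of $u_2$ surjects onto its dual. So $\mathfrak F$ is composed of surjective smooth pull-backs, a closed embedding, Artin--Schreier twists and a Fourier transform. This proves the claim. The transform is a multiple of an isometry, and the multiple is independent of $j_0$ because $\omega$ is unitary.

Lemma~\ref{lem smooth} now computes $(\mathfrak F\mathcal F)^*$ over $\zeta_0$. It is the transform of the function in the statement. The lemma follows by injectivity.
\end{proof}

Push forward along $\mathcal Z\to B_0$. The image of $\mathcal F$ is the function $\Psi_1(s;y,x)$ on $\mathcal V$ attached to $\Phi=S_\lambda\Phi_\circ$, formed over $\A_f$ with the character $\psi_m$. By Lemma~\ref{lem star},
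\[
\Psi_1^*\sim\Psi_1+\Psi_{\mathcal E}.
\]
We decompose the boundary into $\bar U(\A_f)$-orbits. For fixed $s$ and $m_2$, this shows that $\Psi_{\mathcal E}$ is a combination of the functions $\Psi_1$ attached to $R(g_M)\Phi$. Here $g_M\in M(\A_f)$ is a boundary point of $\bar S_1$, trivial away from $D_1$.

By \eqref{eq r1},
\[
\mathbf I\sim\int_{\A_f}\Psi_1(s;y,x)\,\psi\Big(\frac{x^3}{27y}-\frac{sm_1x}{y}\Big)\,dx.
\]
We reach the right side from $\Psi_1$ in three steps, each of which commutes with $*$ up to $\sim$.
\begin{enumerate}
\item By \eqref{eq ybound}, $\Psi_1$ is supported on the subbundle $y\in z^{-3a}\oo$. Restrict to it and pull back by $Q_2\mapsto z^{-3a}Q_2$. This map is smooth for large $d_2$.
\item Pull back to a finite quotient of $D_1^{-d_4}\oo$ on which $\psi(x^3/(27y))$ is defined. Multiply by this function and take the Fourier transform in $x$.
\item Since $\Phi$ is right $N_\alpha(\hat\oo)$-invariant, the result is supported on the subbundle where the dual variable lies in $(s/y)\oo$. Restrict to it and pull back by $m_1\mapsto sm_1/y$. This map is smooth for large $d_3$.
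\end{enumerate}

The same steps carry $\Psi_{\mathcal E}$ to a combination of the orbital integrals of the functions $R(g_M)\Phi$. At some place dividing $D_1$, the torus part of $g_M$ is not dominant for $N$, because $g_M$ is a boundary point. At that place $m_1$ and $m_2$ are units. The orbital integral is a Whittaker functional, so it vanishes on this translate of a $K$-fixed vector. Hence $\Psi_{\mathcal E}$ contributes nothing on $B$, and $\mathbf I$ is self-dual. This proves Proposition~\ref{prop dual}.\qed

\section{Proof of the Fundamental Lemma}\label{sec FL}

\subsection{Positive characteristic}
Keep the notation of Section~\ref{sec dual}. Multiply $\mathbf I$ and $\mathbf I'$ by $q^{n(3a+b-(d_1+d_2)/2)}$, and call the results $f$ and $f'$.

Let $B^\circ\subset B$ be the dense open set where $D$ is squarefree. By Lemmas~\ref{lem leading}, \ref{lem units} and \ref{lem simple}, the two functions agree on $B^\circ$. Their common value is a product of normalized sums $q_v^{-1/2}\Kl_i$ over the zeros of $Q_1Q_2$. Up to sign, this is the trace function of a non-zero lisse sheaf that is pure of weight zero. So $f$ and $f'$ are both self-dual of weight $\dim B$.

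We claim that the complement of $B^\circ$ contributes $O(q^{n(\dim B-1)})$ to $\sum\abs f^2$ and to $\sum\abs{f'}^2$. Let $i_v$ and $j_v$ be the orders of $Q_1$ and $Q_2$ at $v$. Fix $(i_0,j_0)$, together with the degrees and the orders $(i_v,j_v)$ of the other places dividing $D$. There are finitely many such types. The proportion of pairs $(Q_1,Q_2)$ of a given type is
\[
O\Big(q^{-n(i_0+j_0)}\prod_{v\ne0}q_v^{1-i_v-j_v}\Big).
\]

Fix such a pair and average over $m$. For large $d_3$, Lemma~\ref{lem units} and the Chinese remainder theorem apply. They show that the local parameters are independent, and that each is uniformly distributed over a coset of a subgroup of index three in $\O_v^*\times\O_v^*$. Thus the contribution of the type, divided by $q^{n\dim B}$, is
\[
O\Big(\mathfrak m(i_0-b,j_0-3a;S_\lambda\Phi_\circ)\prod_{v\ne0}q_v\,\mathfrak m(i_v,j_v;\Phi_\circ)\Big),
\]
and similarly for $f'$. By Proposition~\ref{prop mean} and its proof, all the factors are bounded. Outside $B^\circ$, one of them is $O(q^{-n})$. This proves the claim, and Lemma~\ref{lem zero} gives $f=f'$.

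It remains to isolate the place $z=0$. Let $(s,y)$ be a point over $k((z))$ in the range allowed by Lemma~\ref{lem leading}. Choose $Q_1$, and then $Q_2$ of large degree, that approximate $z^bs$ and $z^{3a}y$. We may arrange that their other zeros are simple and distinct. Take $m_1$ and $m_2$ close to $1$ at $z=0$.

The local factors away from $0$ agree on the two sides, and we can make them non-zero. A sum $\Kl_2$ is congruent to $-1$ modulo the prime above $p$, so it never vanishes. At a zero of $Q_2$, the cubic sum is, as a function of $m_1$, the Fourier transform of a non-constant function. It is therefore non-zero for some unit $m_1$.

Cancelling these factors gives $I(s,y;S_\lambda\Phi_\circ)=I'(s,y;S'_\lambda W_\circ)$. By Lemma~\ref{lem units} this holds for every $\psi$ of conductor $\O$. Theorem~\ref{thm FL} follows in positive characteristic.

\subsection{Characteristic zero}
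We use the transfer principle of Cluckers and Loeser \cite{CL}. It states that, in large residual characteristic, the validity of an identity between integrals of motivic exponential functions depends only on the residue field. The bound on the characteristic is uniform in definable families. We apply it to $T_\lambda$ and $T'_\lambda$, with $\lambda$, $s$ and $y$ as parameters.

The relative integrand is a motivic exponential function, by the Iwasawa decomposition and \eqref{eq weil}. Matsumoto's cocycle is given piecewise by products of tame symbols. The group $K$ is boundedly generated by its root subgroups, on which the splitting is canonical. So the root of unity in $T'_\lambda(n_1\sigma(s,y)n_2)$ is the value of a cubic character on a definable class in $k^*/k^{*3}$.

Add a non-cube $\delta\in k^*$ as a parameter. Let $I'_0$, $I'_1$ and $I'_2$ be the integrals, with the root of unity omitted, over the sets where this class is $1$, $\delta$ and $\delta^2$. The theorem for both cubic characters is equivalent to the two identities
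\[
I'_1=I'_2,\qquad I'_0-I'_1=I.
\]
These are identities of motivic exponential functions, and they transfer. This completes the proof of Theorem~\ref{thm FL}.\qed

\section{Comparison of the relative trace formulas}\label{sec global}

We return to the number field $E$. Its archimedean places are complex. Let $S$ be a finite set of places that contains them, and outside of which Theorem~\ref{thm FL} applies. Let $\H^S$ be the spherical Hecke algebra away from $S$. Our test functions are $\Phi=\Phi_S\otimes\Phi_\circ^S$ and $W=W_S\otimes W_\circ^S$. We call $(\Phi,W)$ a \emph{matched pair} if both are pure tensors and, for each $v\in S$, the components $\Phi_v\in\swrz_1+\swrz_2$ and $W_v\in\swrz'_1+\swrz'_2$ match. Form the series
\[
\Theta_\Phi(g)=\sum_{\delta\in J(E)\bs G(E)}\ \sum_{v\in E^2}\Phi(\delta g)(v),\qquad\Theta_W(g)=\sum_{\delta\in N'(E)\bs G(E)}W(\delta g).
\]
The first has moderate growth, and the second has compact support modulo $G(E)$. Unfolding gives
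\begin{equation}\label{eq unfold}
\langle\varphi,\Theta_\Phi\rangle=\int_{J(\A)\bs G(\A)}\Per(R(g)\varphi,\Phi(g))\,dg.
\end{equation}

\subsection{The geometric sides}

\begin{proposition}\label{prop geometric}
For a matched pair and $f\in\H^S$ we have $\Whit(\Theta_{f\Phi})=\Whit'(\Theta_{\Sh(f)W})$.
\end{proposition}

\begin{proof}
Because of the supports at $S$, only $\delta\in\Omega$ contributes on the relative side. The set $\Omega$ consists of two $(P,N)$-double cosets.

On the open one, write $\delta=h(s)u$ with $u\in\bar U(E)$. For $y\ne0$ the group $N_\alpha(E)$ permutes the points $(y,x)$ simply transitively, and we obtain $I(s,y)$. For $y=0$ the integral over $N_\alpha(E)\bs N_\alpha(\A)$ forces $x^2=9s$, and we obtain $I_1(\tau)$. On the other coset, take $\delta\in\sm{0}{1/\tau}{-\tau}{0}U_Q(E)$. The integral over $N_{-\gamma}(E)\bs N_{-\gamma}(\A)$ forces $y=\tau^2$, and we obtain $I_2(\tau)$. Thus
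\[
\Whit(\Theta_{f\Phi})=\sum_{s,y\in E^*}I(s,y;f\Phi)+\sum_{i=1}^2\sum_{\tau\in E^*}I_i(\tau;f\Phi).
\]

On the cover, only the three Bruhat cells in $P_1wP_1\cup P_2wP_2$ contribute. Their relevant orbits are represented by $\sigma(s,y)$ and $\sigma_i(\tau)$, since the splitting over $G(E)$ respects canonical lifts. So we obtain the same expansion with $I'$ and $I'_i$. The terms agree by Theorem~\ref{thm FL}, Proposition~\ref{prop transfer}(2) and the product formula for $\abs3$.
\end{proof}

\subsection{The spectral sides}
Fix $v_0\notin S$, and let $q$ and $\varpi$ refer to this place. Let $\z$ be the Hecke operator at $v_0$ with Satake transform
\[
\hat\z=\prod_{a\text{ short}}(1-q^{-1}e^{a^\vee}).
\]
The coroots in this product are the long roots of the dual group.

\begin{lemma}\label{lem L2}
The function $\Theta_{\z\Phi}$ and all its derivatives are square integrable.
\end{lemma}

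\begin{proof}
We bound $\langle\varphi,\Theta_{\z\Phi}\rangle$ by a multiple of $\|\varphi\|_2$, for smooth $\varphi$ of compact support that are spherical at $v_0$. Use \eqref{eq unfold} and the Dixmier--Malliavin theorem. It then suffices to bound $\Per(\z\varphi,\phi)$ by the seminorms of uniform moderate growth of $\varphi$, when $\phi_{v_0}=\phi_\circ$. We ignore terms that satisfy such a bound.

Only the cusp of $L_\alpha(E)\bs L_\alpha(\A)$ is at issue. There we may replace the integral over $U(E)\bs U(\A)$ by its constant term along $N_\alpha$, and so evaluate it at the points $\alpha^\vee(t)k$. Here $\abs t$ is large and $k$ lies in the maximal compact subgroup of $L_\alpha(\A)$. Unfold the theta series, use \eqref{eq weil}, and integrate over $k$. We are left with a multiple of
\[
\int_{t\in E^*\bs\A^*,\ \abs t>1}\abs t^{-4}\int_{A(E)\bs A(\A)}(\z\varphi_1)(u\alpha^\vee(t))\psi(u_\eta)^{-1}\,du\,d^*t.
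\]
The function $\varphi_1$ is an average of right translates of $\varphi$ against a Schwartz function. It is spherical at $v_0$, and its seminorms are bounded by those of $\varphi$.

Let $Q^\sharp$ be the parabolic subgroup defined by the cocharacter $\alpha^\vee$. Its Levi subgroup contains $L_\eta$ and has center $\alpha^\vee(\mathbb G_m)$. Its modulus at $\alpha^\vee(t)$ is $\abs t^{10}$. By \cite[I.2.10]{MW}, we may replace $\z\varphi_1$ by its constant term along $Q^\sharp$.

On the normalized constant term, $e^{\pm\alpha^\vee}$ acts by $t\mapsto t\varpi^{\pm1}$. Since $\hat\z$ is divisible by $1-q^{-1}e^{\alpha^\vee}$, the integrand takes the form $f(t)-f(t\varpi)$, with $f$ of rapid decay. The integral of this difference is the integral of $f$ over a fixed compact set. It satisfies the required bound.
\end{proof}

Let $c=(c_v)_{v\notin S}$ be a family of Satake parameters. Let $\Pi_c$ be the corresponding eigenspace of $\H^S$ in the cuspidal spectrum of $G(\A)$. Let $\Pi'_c$ be the eigenspace in the genuine discrete spectrum of $G'(\A)$. Write $\Theta^c_\Phi$ and $\Theta^c_W$ for the projections to these spaces.

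\begin{proposition}\label{prop spectral}
If $\hat\z(c_{v_0})\ne0$, then $\Whit(\Theta^c_\Phi)=\Whit'(\Theta^c_W)$ for every matched pair.
\end{proposition}

\begin{proof}
The algebra $\H^S$ acts on both $L^2$-spaces by commuting bounded operators, and it has self-adjoint generators. By the Stone--Weierstrass theorem there are $f_n\in\H^S$ that are uniformly bounded on the union of the two joint spectra and converge there to the characteristic function of $c$. They converge strongly to the projection onto the $c$-eigenspace.

By Lemma~\ref{lem L2}, the convergence on $\Theta_{\z\Phi}$ and $\Theta_W$ holds with all derivatives. It is therefore locally uniform, and we may pass to the limit in Proposition~\ref{prop geometric} with $f=f_n\z$.

The $c$-eigenspaces lie in the discrete spectra \cite{MW}. Indeed, in a continuous family of Eisenstein series the parameter at $v_0$ takes a given value only on a null set. The residual spectrum of $G$ contains no generic representation \cite{Kim,KS,Za}. So the limit is the stated identity multiplied by $\hat\z(c_{v_0})$.
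\end{proof}

\subsection{Distributions concentrated at the origin}
We must now show that matched pairs are enough to detect non-vanishing.

\begin{lemma}\label{lem origin}
Let $F=E_v$. Let $\mathcal D$ be a continuous $(N,\psi_N)$-equivariant functional on $\swrz$ that vanishes on $\swrz_1+\swrz_2$, and put $\mathcal D_\Phi(g)=\mathcal D(R(g)\Phi)$.
\begin{enumerate}
\item If $F=\C$, then every $\mathcal D_\Phi$ is square integrable on $N(F)\bs G(F)$.
\item If $F$ is non-archimedean and $\mathcal D\ne0$, then the functions $\mathcal D_\Phi$ form a representation that is not admissible.
\end{enumerate}
The same holds for $\swrz'$ and $N'$.
\end{lemma}

\begin{proof}
We use Bruhat's method. A family of double cosets supports no equivariant functional, even with transversal derivatives, when the unipotent stabilizers act incompatibly with the character.

For $\swrz'$, the functional is supported on the Bruhat cells of length at most four. The only relevant orbit there is $N'$. Hence $\mathcal D(W)=(R(u)W)(1)$, where $u$ lies in the enveloping algebra if $F=\C$ and is a scalar otherwise. Both statements follow.

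For $\swrz$ there are six $(P,N)$-double cosets. They correspond to the six conjugates of $N$ that contain $TN_\alpha\cap N$ and are normalized by $T$. The $j$-th conjugate, $0\le j\le5$, meets $U$ in the first $j$ of the root subgroups for
\[
\gamma,\quad2\alpha+\beta,\quad\eta,\quad\alpha+\beta,\quad\beta.
\]
We examine them in turn.
\begin{itemize}
\item On the open coset $j=0$, the functional vanishes because it kills $\swrz_1$.
\item For $j=1$ the root $\gamma$ is simple. The support therefore lies in $y\ne0$, where the functional vanishes because it kills $\swrz_2$.
\item For $j=2$ the root $2\alpha+\beta$ is simple, and $\gamma$ and $\alpha$ are not. This forces $y=0$ and $x\ne0$. But at such points $N_\alpha$ acts by a non-trivial character.
\item For $j=4,5$ the root $\eta$ is not simple, which contradicts the central character of $\omega$.
\item For $j=3$ the root $\eta$ is simple, and the central character singles out one $(J,N)$-double coset.
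\end{itemize}

After a translation we may replace $N$ by the group $N^\sharp$ with simple roots $\eta$ and $-\alpha-\beta$. Then $\mathcal D$ is supported on the closed set $JN^\sharp$, and $J\cap N^\sharp=N_\alpha A$. Apply Frobenius reciprocity to the jets along this set. Since $A$ forces the support to be the origin of $F^2$, we obtain
\[
\mathcal D(\Phi)=\int_{F^2}\big(R(u)R(x_{-\beta}(b_1)x_{-\alpha-\beta}(b_2))\Phi\big)(1)(0,0)\,\psi(-b_2)\,db_1\,db_2,
\]
with $u$ as before.

The roots that are positive on $\alpha^\vee$ are $\alpha$, $\gamma$, $2\alpha+\beta$, $-\beta$ and $-\alpha-\beta$. We remove the first three from $u$ by left invariance, and the last two by integration by parts. Then $u_t=\Ad(\alpha^\vee(t))^{-1}u$ is bounded for $\abs t\le1$. By \eqref{eq weil},
\begin{equation}\label{eq wall}
\mathcal D_\Phi(\alpha^\vee(t)g)=\abs t^6\int_{F^2}\big(R(u_t)R(x_{-\beta}(b_1)x_{-\alpha-\beta}(b_2)g)\Phi\big)(1)(0,0)\,\psi(-tb_2)\,db_1\,db_2.
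\end{equation}

Let $F=\C$ and $g=\eta^\vee(t')k$, with $k$ in the maximal compact subgroup. The integral vanishes for small $\abs{t'}$, because $\Phi$ has compact support on $J\bs G$. It has polynomial growth, with an exponent independent of $\Phi$. As for any Whittaker function, it therefore decays rapidly when a simple root is large. The modulus of $N^\sharp$ is $\abs t^{10}\abs{t'}^2$, so the factor $\abs t^6$ gives (1).

Let $F$ be non-archimedean and $g\in L_\eta(F)$. For small $t$, the integral in \eqref{eq wall} is a function $\mathcal C_\Phi(g)$ independent of $t$. The map $\mathcal D_\Phi\mapsto\mathcal C_\Phi$ factors through the Jacquet module along $Q^\sharp$. We may prescribe the restriction of $\Phi$ to the locally closed set $J\bs PQ^\sharp$ to be any compactly supported section. Hence the $\mathcal C_\Phi$ include all compactly supported Whittaker functions on $L_\eta(F)/\{\pm1\}$. So the Jacquet module is not admissible, and (2) follows.
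\end{proof}

\begin{proposition}\label{prop enough}
If the functional $\Phi_S\mapsto\Whit(\Theta^c_\Phi)$ vanishes on $\bigotimes_{v\in S}(\swrz_1+\swrz_2)$, then it is zero. The same holds for $W_S\mapsto\Whit'(\Theta^c_W)$.
\end{proposition}

\begin{proof}
The two cases are alike. We remove the restriction one place at a time, beginning with the archimedean places. Fixing the other components gives a functional $\mathcal D$ as in Lemma~\ref{lem origin}.

Let $v$ be complex and $f\in C_c^\infty(G(\C))$. The function $g\mapsto\mathcal D(R(f)R(g)\Phi_v)$ is a matrix coefficient of $\Pi_c$, which is a direct sum of irreducible representations. By Lemma~\ref{lem origin}(1), it is also a matrix coefficient of $L^2(N(\C)\bs G(\C),\psi_N)$. The latter has no irreducible subrepresentation, by the Whittaker--Plancherel theorem \cite[Chapter~15]{Wa}. The two representations are disjoint, so the coefficient vanishes and $\mathcal D=0$.

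The archimedean components are now arbitrary. At a fixed finite level, consider the vectors of $\Pi_c$ whose Whittaker distributions vanish on $G(E_\infty)$. They form a closed invariant subspace, which is stable under isotypic projections. We may therefore project $\Theta^c_\Phi$ to one irreducible representation of $G(E_\infty)$ and one type for the maximal compact subgroup.

Now let $v\in S$ be finite, and fix the other components. By Harish-Chandra's finiteness theorem, the projected forms span an admissible representation at $v$. Lemma~\ref{lem origin}(2) gives $\mathcal D=0$. We conclude by summing over the projections.
\end{proof}

\subsection{Proof of Theorem~\ref{thm global}}
Assume (1), and choose $\varphi$ and $\phi$ with $\Per(\varphi,\phi)\ne0$. Take $S$ so large that both are unramified outside $S$. By \cite{Li}, no root takes the value $q_v$ at $c_v$ for $v\notin S$. In particular $\hat\z(c_{v_0})\ne0$.

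By \eqref{eq unfold}, we have $\langle\varphi,\Theta_\Phi\rangle\ne0$ for some $\Phi_S$ supported near the identity. Since $\varphi$ lies in the generic cuspidal spectrum, the Whittaker function of $\Theta^c_\Phi$ is non-zero. By the Casselman--Shalika formula it is non-zero on $G(E_S)$. After a translation, $\Whit(\Theta^c_\Phi)\ne0$.

By Propositions~\ref{prop enough} and \ref{prop transfer}(1), we may take $\Phi$ to belong to a matched pair $(\Phi,W)$. Proposition~\ref{prop spectral} gives $\Whit'(\Theta^c_W)\ne0$. So some representation of class $c$ in the genuine discrete spectrum is generic, and (2) holds.

Assume (2), and choose a form $\varphi'$ of class $c$ in the discrete spectrum with $\Whit'(\varphi')\ne0$. Take $S$ so large that $\varphi'$ is unramified outside $S$, and choose $v_0\notin S$ with $\hat\z(c_{v_0})\ne0$. Then $\langle\varphi',\Theta_W\rangle\ne0$ for some $W_S$. It follows that
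\[
\int_{N'(\A)\bs G(\A)}\Whit'(R(g)\Theta^c_W)\,\overline{W(g)}\,dg=\|\Theta^c_W\|^2\ne0.
\]
After a translation at $S$, we have $\Whit'(\Theta^c_W)\ne0$.

The same three propositions now give a function $\Phi$ with $\Whit(\Theta^c_\Phi)\ne0$. Hence $\Theta_\Phi$ is not orthogonal to some irreducible representation of class $c$ in the generic cuspidal spectrum. By \eqref{eq unfold}, the period $\Per$ is non-zero on that representation. This proves (1).\qed

\end{document}
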